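\documentclass[a4paper]{article}
\usepackage{amsmath, amssymb, amsthm}
\title{The spectral expansion conjecture for overconvergent modular functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\begin{document}
\maketitle

\begin{abstract}
We prove the Gouv\^ea--Mazur spectral expansion conjecture in weight $0$, in the strong form stated by Loeffler, for every prime $p$ and every tame level $N$. If $\frac1{p+1}<r<\frac p{p+1}$, the $U$-spectral expansion of an $r$-overconvergent modular function converges to it in the $r$-norm, as the slope cutoff tends to infinity through all real values. The range is optimal: at $r=\frac1{p+1}$ an expansion can diverge even on the ordinary locus.

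Loeffler showed that for $p=2$, $N=1$ and $r\in(\frac5{12},\frac7{12})$ the individual eigenfunctions form a basis. We prove that this is false for every $p$ and every $N>1$. We also give, for each $p$, levels at which expansions diverge when eigenvalues of equal slope are not grouped together.
\end{abstract}

\section{Background}

Let $p$ be a prime, $N$ a positive integer prime to $p$, and $r\in(0,\frac p{p+1})$ a rational number. Write $\cS_0(N,r)$ for the space of rigid functions, vanishing at the cusps, on the region of $X_0(N)_{\Cp}$ where the Hasse invariant has valuation at most $r$. It is a Banach space for the supremum norm $\|\cdot\|_r$, and $U$ acts compactly on it \cite{katz}. Each eigenvalue $\lambda\ne0$ has a projection $\pi_\lambda$ onto its generalised eigenspace \cite{serre}, and we put
\[e_\alpha=\sum_{\ord\lambda\le\alpha}\pi_\lambda\qquad(\ord p=1).\]

Gouv\^ea and Mazur \cite{GM} asked whether the resulting asymptotic expansion of a function $h$ converges to $h$. Loeffler \cite{loeffler} conjectured, for $N=1$, that it does so in the $r$-norm whenever $\frac1{p+1}<r<\frac p{p+1}$; see also \cite[\S3.8]{calegari}. Using the explicit factorisation of $U$ due to Buzzard and Calegari \cite{BC}, he proved that for $p=2$, $N=1$ and $\frac5{12}<r<\frac7{12}$ the eigenfunctions form an orthonormal basis. He obtained conditional results for $p=3,5$. For $p\ge5$, Wang \cite[\S7]{wang} has recently proved density statements for the span of the finite slope subspaces. Convergence requires in addition a uniform bound for the $e_\alpha$.

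\begin{theorem}\label{main}
Let $p$ and $N$ be arbitrary.
\begin{enumerate}
\item If $\frac1{p+1}<r<\frac p{p+1}$, then $\|h-e_\alpha h\|_r\to0$ for every $h\in\cS_0(N,r)$, as $\alpha\to\infty$ through all real values. Moreover, there are $\alpha_1<\alpha_2<\cdots$, tending to infinity, such that the projections $e_{\alpha_{i+1}}-e_{\alpha_i}$ have bounded rank.
\item If $r\le\frac1{p+1}$, there is an $h\in\cS_0(N,r)$ for which the $e_\alpha h$ are unbounded in the supremum norm of the ordinary locus.
\end{enumerate}
\end{theorem}

Thus in case (1), $h$ is the sum of its components of each slope, and $\|h\|_r$ is comparable to the largest of their norms. One cannot in general pass from slopes to eigenfunctions.

\begin{theorem}\label{counter}
Let $p$ be arbitrary and $\frac1{p+1}<r<\frac p{p+1}$.
\begin{enumerate}
\item If $N>1$, then $\cS_0(N,r)$ has no Schauder basis of $U$-eigenfunctions.
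\item Let $M>3$ be a prime, $M\equiv3\bmod4$, modulo which $p$ is not a square. Then $\sum_\lambda\pi_\lambda h$ diverges for some $h\in\cS_0(M^2,r)$.
\end{enumerate}
\end{theorem}

We treat only weight $0$, and we do not decide for which $p$ there is a basis of eigenfunctions in level $1$.

The proofs use the period map of Gross and Hopkins \cite{GH} to turn the equation $(\lambda-U)f=\lambda g$ into a discrete Riemann--Hilbert problem, a $p$-adic analogue of those in \cite{borodin}. We exchange its first $n$ poles for zeros, a device borrowed from the asymptotic theory of discrete orthogonal polynomials \cite{BKMM}. The new problem is $p$-adically continuous in $n$, and both theorems come from studying its limits. We also use a version of Loeffler's residue pairing, and the quaternionic description of the supersingular locus as in \cite{letters}.

Throughout, $Q=p+1$. Implied constants are independent of the indices $n,k,l$ and of the functions being estimated. We write $\poly(k)$ for a bound $C(1+|k|_\infty)^C$, and similarly $\poly(k,l)$.

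\section{A useful coordinate}

Choose a prime $\ell\ge5$, not dividing $Np$, modulo which $p$ is not a square. Let $X\to X_0(N)$ be the cover given by a basis of $E[\ell]$ up to scalars, with group $\Gamma=\PGL_2(\mathbb F_\ell)$. Let $X(r)$ be its $r$-overconvergent locus and $\cS(r)$ the cuspidal functions there, so that $\cS_0(N,r)=\cS(r)^\Gamma$. Let $\varphi$ be the quotient by the canonical subgroup. For $s<1/Q$ it is a finite flat map $X(s)\to X(ps)$ of degree $p$, and $Vf=f\circ\varphi$, $U=p^{-1}\operatorname{Tr}_\varphi$.

Let $\Sigma$ be the set of supersingular points of $X$ in characteristic $p$. Their automorphism groups are $\{\pm1\}$, so their residue discs are Lubin--Tate discs. Frobenius is an involution $\sigma$ of $\Sigma$. It has no fixed point, because it exchanges the two components of $X$. Put $H=\Cp^\Sigma$, with its standard bilinear form $\langle\,,\rangle$. A function on the union of the discs will be regarded as $H$-valued, and $\oint$ denotes the residue around a circle, summed over $\Sigma$ where appropriate.

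\begin{lemma}\label{coord}
There are $c\in\Cp$ with $\ord c=(p-1)/Q$, a radius $R_0>1$ with $|c|R_0^p<1$, and in each supersingular disc a subdisc $|x|\le R_0$ with coordinate $x$, such that the functions
\[y=x^{-1}+x^p,\qquad z=1/y\]
have the following properties.
\begin{enumerate}
\item On $|c|<|x|\le R_0$ the Hasse invariant has valuation $1/Q+\ord x$. The map $\varphi$ takes this annulus into $|x|<1$, and $z\circ\varphi=cy$.
\item Each branch $\gamma$ of a Hecke correspondence prime to $p$ satisfies $z\circ\gamma=\zeta_\gamma z(1+t_\gamma)$ on $|c|<|x|<1$, where $\zeta_\gamma^Q=1$ and $|t_\gamma|\le p^{-1/Q}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S\S23, 25]{GH}. The Lubin--Tate disc has a coordinate $u$, lifting the Hasse invariant, in which the period map is $P=P_1/P_0$, where $P_0=\lim A_i$, $P_1=\lim A_i'$ and
\[A_0=1,\quad A_0'=u,\quad A_{i+1}=A_i+p^{-1}u^{p^{2i+1}}A_i',\quad A_{i+1}'=A_i'+u^{p^{2i+2}}A_{i+1}.\]
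An isogeny of deformations transforms periods according to its reduction. The Frobenius endomorphism $\Pi$ acts by $P\mapsto p/P$. An automorphism acts by $P\mapsto(\bar aP+p\bar b)/(bP+a)$, with $a,b\in W(\mathbb F_{p^2})$ and $a$ a unit.

As $\sigma$ has no fixed points, we may identify the formal groups at the points of $\Sigma$ with the standard one so that every Frobenius isogeny is $\pm\Pi$. Choose $\varpi$ with $\varpi^Q=p$, and set $t=u/\varpi$, $z=P/\varpi$, $c=p/\varpi^2$. On $|t|\le1$ the recursion gives $P_0\equiv1+t^Q$ and $P_1/\varpi\equiv t$ modulo the maximal ideal. Hence the equation
\[(P_1/\varpi)(1+x^Q)-P_0x=0\]
has the approximate root $x=t$, with derivative congruent to $-1$. Hensel's lemma gives a root with $|x-t|<1$ on this disc, and so on a slightly larger one. This is the required coordinate. The assertions follow from the transformation rules and the effect of $\varphi$ on the Hasse invariant \cite[Theorem 3.10.7]{katz}.
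\end{proof}

Until further notice $1/Q<r<p/Q$, and $\rho=p^{1/Q-r}$. Thus
\[|c|<\rho<1,\]
and the boundary of $X(r)$ is $|z|=\rho$. On $|x|<1$ the function $z$ is a coordinate, and we write $F_j$ for the coefficient of $z^j$ in a Laurent expansion there.

We need two standard consequences of the Mayer--Vietoris sequence for $X(s)$ and its complementary discs. First, taking principal parts on the boundary embeds $\cS(s)$ as a closed subspace of finite codimension in the space of all principal parts. In particular
\begin{equation}\label{norm}
\|f\|_r\asymp\sup_{m\ge1}|f_{-m}|\rho^{-m}.
\end{equation}
Second, by Serre duality, a function $F$ on the boundary extends to $X(s)$ if and only if $\oint F\omega=0$ for every holomorphic differential $\omega$ on $X(s)$.

Let $\cW$ be the Banach space of $H$-valued functions on $|z|=\rho$. For $w\in\cW$, write $w[k]$ for the coefficient of $z^{-k}$. Define
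\[\iota_n:\cS(r)\to\cW,\qquad\iota_ng=z^ng,\qquad\text{so that}\quad\|\iota_ng\|=\rho^n\|g\|_r.\]
If $w$ is a Laurent polynomial in $z$, then for large $n$ there are $g_n\in\cS(r)$ with
\begin{equation}\label{approx}
\iota_ng_n=w+O(\rho^n),\qquad\|g_n\|_{1/Q}\ll1.
\end{equation}
Indeed, $y^nw$ is a Laurent polynomial in $x$, uniformly bounded on $|x|=1$. Up to terms of bounded order, its principal part is therefore that of a bounded $g_n\in\cS(1/Q)$. In particular every $w\in\cW$ is the limit of some sequence $\iota_ng_n$.

\section{Interpolation of Laurent coefficients}

We shall interpolate $F_j$ as a function of $j$. This variable ranges over $Q$ copies of the affine line, indexed by a \emph{class} $e\in\mathbb Z/Q$. An integer $m$ is placed on the copy of class $m$. The maps $j\mapsto-j$ and $j\mapsto j+m$ act on classes in the evident way. The symbol $[j]$ means $j$ on class $0$, and $1$ on the other classes.

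On class $e$, with $0\le e\le p$, write $j=Qa+e$ and consider the complex function
\[v(j)=\frac{\Gamma(j)}{\Gamma(a+1)\Gamma(j-a)}.\]
For integers $m\ge1$ we have $v(m)=\binom{m-1}{\lfloor m/Q\rfloor}$, and $v$ has a simple zero at $-m$. The reflection formula gives
\begin{equation}\label{reflect}
v'(-m)v(m)=-\kappa_m/m,
\end{equation}
where $\kappa=p^2/Q^2$ on class $0$ and $\kappa=p/Q^2$ otherwise. Also
\begin{equation}\label{vshift}
\frac{v(j+1)}{v(j)}=\frac{u(j)\,j}{[j][j+1]},\qquad
u(j)=\begin{cases}Q/p&e=0,\\1/(pa+e)&0<e<p,\\Q&e=p.\end{cases}
\end{equation}
Only rational numbers and rational functions derived from $v$ will be used $p$-adically.

Fix a large power $D$ of $p$. Put $\delta=|D|$ and $R=p^{\delta/(pQ)}$; we require $D\ge p^2$ and $R^p<R_0$. Let $s=1/Q-\log_pR$, so that $X(s)$ has boundary $|x|=R$. On this circle $y$ has degree $p$. For a function $F$ on it, let $\sum F_j'z^j$ be the average of $F$ over the fibres of $y$, and put $F^0=F-\sum F'_jz^j$. For $f\in\cS(s)$ we have $f^0=f-VUf$.

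Consider the $QD$ closed discs of radius $\delta$ about the integers in the $j$-lines. Let $Z$ consist of their points at distance exactly $\delta$ from $\Zp$; each component of $Z$ is a disc with $p$ holes. Put $\cB=\mathcal O(Z)$. Each $\Phi\in\cB$ is uniquely $\Phi^++\Phi^-$, where on each component $\Phi^+$ extends to the disc, and $\Phi^-$ extends outwards and vanishes at infinity. The functions $\Phi^+$ form a ring $\cB^+$, in which $u(j)$ is a unit.

A fraction $1/(j-m)$ is understood to be supported on the disc containing $m$. Call $\Phi$ \emph{tame} if $\Phi^-=\sum_{m\in\mathbb Z}\xi_m/(j-m)$, with $\xi_m$ decaying exponentially. A tame function has a residue at each integer, and a value wherever that residue is zero, since $|m|^{-1}\le|m|_\infty$ for $m\neq0$.

\begin{proposition}\label{mellin}
There is a continuous linear map $F\mapsto\Phi_F$, from functions on $|x|=R$ to $\cB$, with the following properties.
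\begin{enumerate}
\item If $F$ is holomorphic on $\rho\le|x|\le R$, then $\Phi_F$ is tame, with poles only at negative integers. Put $F_j^\flat=\frac pQ(F_j-F'_j)$. For $m\ge1$,
\[v(m)\Phi_F(m)=F_m=-pF'_m,\qquad\Res_{-m}\Phi_F=-m\,v(m)F^\flat_{-m}/\kappa_m.\]
\item If $\partial=z\,d/dz$, then $\Phi_{\partial F}=j\Phi_F$. Also $\Phi_{yF}(j)=\frac{v(j+1)}{v(j)}\Phi_F(j+1)$.
\item $\oint F^0\,dG=-\frac Qp\oint\kappa\,\Phi_F(j)\Phi_G(-j)\,dj$, the right side being summed over the discs.
\item $\|\Phi_F\|\asymp\|F^0\|$.
\item The space $\cL=\{\Phi_f:f\in\cS(s)\}$ is closed in $\cB\otimes H$, and $\Phi\mapsto\Phi^+$ is compact on $\cL$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $i=Qb+e$, let $\Phi_{x^i}$ vanish off class $e$, and on class $e$ let it be the rational function
\[\Phi_{x^i}=i\,\frac{\Gamma(a+1)\,\Gamma(pa+e)}{\Gamma(a-b+1)\,\Gamma(pa+e+b+1)}.\]
Its poles in $\Zp$ are simple and lie at negative integers. Its other poles have $|a|=p$. On $Z$, a product of $t$ consecutive factors $a+m$ has valuation $t(1-\delta)/(p-1)+O(1)$. For factors $pa+m$ the same holds with $\delta/p$ in place of $\delta$. Hence
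\begin{equation}\label{monomial}
\|\Phi_{x^i}\|\ll|i|R^i,
\end{equation}
and the map extends by continuity.

Let $F=x^i$, let $j\ne0$ be an integer of class $e$, and put $t=a-b$. Expanding $y^j$ on the two sides of $|x|=1$ gives
\[F_j=\frac ij\binom jt,\qquad F_j'=-\frac i{pj}\binom j{j-t},\]
where a binomial coefficient with negative lower entry is zero. On the other hand,
\[v\Phi_F=\frac ij\,\frac{\Gamma(j+1)}{\Gamma(t+1)\Gamma(j-t+1)}.\]
As $a$ varies, $j$, $t$ and $j-t$ vary at the rates $Q$, $1$ and $p$. So this function takes the value $F_j^\flat$ at every nonzero integer. With \eqref{reflect}, this proves (1) for Laurent polynomials. The general case follows by continuity, as $|F_{-m}^\flat|\ll\|F\|\max(\rho,R^{-p})^m$.

Two tame functions with the same residues, and the same values at positive integers, are equal. So (2) follows from (1) for Laurent polynomials, and then holds by continuity.

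For Laurent polynomials $F$ and $G$, the residue of $F\,dG$ may be computed on an inner circle. On $|x|=R$ the function $z$ has winding number $-p$. Therefore
\begin{equation}\label{planch}
\oint F^0dG=\sum_jj(F_{-j}G_j+pF'_{-j}G'_j)=\frac Qp\sum_{m\ge1}m(F^\flat_{-m}G_m-F_mG^\flat_{-m}).
\end{equation}
By (1) and the residue theorem this is (3), which again extends by continuity.

Since $\Phi_1=0$, part (2) shows that $\Phi_{y^m}=0$ for all $m\in\mathbb Z$. Hence $\Phi_F=\Phi_{F^0}$. Taking $G=x^i$ in (3) and using \eqref{monomial} bounds $F^0$, up to a constant term, by a multiple of $\|\Phi_F\|$. Since $F\mapsto F^0$ is a bounded projection killing constants, (4) follows.

By (4), $\cL$ is isomorphic to the closed subspace $\Ker U$ of $\cS(s)$. The maximum principle bounds $f\in\cS(s)$ on $|x|=R^p$ by $\|f\|_s$. Apply \eqref{monomial} with both $\delta$ and $p\delta$. It shows that $\Phi_f$ extends boundedly to the region at distance between $\delta$ and $p\delta$ from $\Zp$. So $\Phi_f^+$ extends boundedly to strictly larger discs, which proves (5).
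\end{proof}

For $f\in\cS(r)$, Lemma \ref{coord} and part (1) give
\begin{equation}\label{U}
f'_{-j}=c^j\sigma(Uf)_j\quad(j\in\mathbb Z),\qquad(Uf)_{-m}=-p^{-1}c^m\sigma f_m\quad(m\ge1).
\end{equation}

\section{Computation of the resolvent}

For $n\ge1$ put
\[B_n(j)=\prod_{0<m<n}\frac{[j-m]}{[j+m]},\qquad v_n=vB_n.\]
Then \eqref{vshift} gives
\begin{equation}\label{shift}
\frac{v_n(j+1)}{v_n(j)}=\frac{u(j)\,j}{[j+1-n][j+n]}.
\end{equation}
From now on $Q\mid n$, so that $B_n(-j)=1/B_n(j)$. On $Z$ we have
\begin{equation}\label{Blip}
B_n=1+O(|n|),\qquad B_{n'}/B_n=1+O(|n'-n|)
\end{equation}
when $|n|<\delta$, respectively $|n'-n|<\delta$. For the first estimate, pair $[j-m]$ with $[j+n-m]$. For the second, the numerator and denominator are products of $[j+m]$ over two intervals of length $n'-n$, and moving such an interval by one step changes the product by a factor $1+O(|n'-n|/\delta)$.

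Put
\[\Lambda_n=v_n(n)=\frac{2p}Q\,\frac{n!\,(n/Q)!}{(pn/Q)!\,(2n/Q)!},\qquad\lambda_n=\frac{Q}{2p^2}\,c^n\Lambda_n^2.\]
If $s_p$ denotes the sum of the base $p$ digits, then
\begin{equation}\label{Lambda}
\ord\Lambda_n=\ord(2p)+\frac{s_p(2n/Q)-s_p(n)}{p-1},\qquad
\left|\frac{\Lambda_{n+Q}}{\Lambda_n}\right|=\Bigl|\frac1{2p}\prod_{\substack{0<t<Q\\2t\ne Q}}(n+t)\Bigr|.
\end{equation}
In particular $\ord\lambda_n=n\ord c+O(\log n)$.

For $f\in\cS(r)$ and $k>-n$, put $a_k=f^\flat_{-n-k}/\kappa_k$ and $b_k=f_{n+k}/\Lambda_n^2$. Define $j_k$, $\beta_k$, $\eta_k$ and $\psi_k$ by the table
\[\begin{array}{c|cccc}
&j_k&\beta_k&\eta_k&\psi_k\\\hline
k\ge0&n+k&v_n(n+k)/\Lambda_n&b_k&-a_k\\
k<0&-n-k&\Lambda_n/\bigl((n+k)v_n'(n+k)\bigr)&a_k&b_k
\end{array}\]
Let $\Phi=\Phi_f/\Lambda_n$ and $\Psi=\Phi/B_n$. By Proposition \ref{mellin}(1), the only poles of $\Psi$ are the points $-j_k$, with residues $(n+k)\beta_k\psi_k$, and $\eta_k=\beta_k\Psi(j_k)$. That is,
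\begin{equation}\label{system}
\Psi^-=\sum_k\frac{(n+k)\beta_k\psi_k}{j+j_k},\qquad\eta_k=\beta_k\Psi^+(j_k)+\sum_lK_{kl}\psi_l,
\end{equation}
where $K_{kl}=\beta_k\beta_l(n+l)/(j_k+j_l)$ if $j_k$ and $-j_l$ lie on the same disc, and $K_{kl}=0$ otherwise. We assume $pQD\mid n$, so that this condition is independent of $n$.

\begin{lemma}\label{beta}
Each $\beta_k$ and $K_{kl}$ is a rational function of $n$ with no pole in $\Zp$. Its supremum and Lipschitz constant on $\Zp$ are at most $\poly(k)$, respectively $\poly(k,l)$. At $n=0$ we have $\beta_0=1$ and, for $m\ge1$,
\[\beta_m=\frac{Qv(m)}{2p},\qquad\beta_{-m}=\frac{p\,v(m)}{Q\kappa_m}.\]
\end{lemma}

\begin{proof}
Iterating \eqref{shift} gives rationality and, with \eqref{reflect}, the values at $0$. It also shows that, up to factors which are units on $\Zp$, the functions $\beta_m$ and $\beta_{-m}$ are
\begin{equation}\label{products}
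\frac{\prod_{0\le t<m}(n+t)}{p^{\lceil m/Q\rceil}\lfloor\frac mQ\rfloor!\prod_{0\le t<m,\,Q\mid t}(2n+t)},\qquad
\frac{\prod_{0<t<m}(n-t)}{p^{\lfloor m/Q\rfloor}\lfloor\frac{m-1}Q\rfloor!\prod_{0<t\le m,\,Q\mid t}(2n-t)}.
\end{equation}

Take $n$ to be a large integer, and count multiples of $p^i$ in the products and the factorial. For $p^i\le4m$, the excess in the numerator is $m(1-2/Q)p^{-i}+O(1)$. These excesses sum to $m/Q+O(\log2m)$, which offsets the power of $p$. For $p^i>4m$, at most one factor $2n\pm t$ of the denominator is divisible by $p^i$. That $t$ is even, and $n\pm t/2$ occurs in the numerator. Hence $|\beta_{\pm m}|\le\poly(m)$.

The same argument allows one further, different, factor $2n\pm t$ in the denominator, provided $Q\mid t$ and $0<t<2m$. This bounds $K_{kl}$ when $k\ne l$ belong to the same row of the table: take $m=\max(|k|_\infty,|l|_\infty)$ and $t=|k|_\infty+|l|_\infty$. If $k=l$, then $(n+l)/(j_k+j_l)=\pm\frac12$. If $k$ and $l$ belong to different rows, then $j_k+j_l=\pm(k-l)$.

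These bounds hold on a dense subset of $\Zp$, so there are no poles in $\Zp$. Each function is thus a polynomial of degree $O(1+|k|_\infty+|l|_\infty)$, divided by factors $1+tn$ with $t\in p\Zp$. By Mahler's expansion, the Lipschitz constant of a polynomial on $\Zp$ is at most its degree times its supremum.
\end{proof}

Below, $L$ is $Q$ times a large power of $p$. For an integer $\nu$ divisible by $L/Q$, the notation $n\to\nu$ means that $n$ tends to infinity through multiples of $L$, while $\varepsilon=n-\nu$ tends $p$-adically to $0$. Anything exponentially small in $n$ is then $O(\varepsilon)$. We say that operators $O_n$ on $\cS(r)$ \emph{have limit} $\bar O$, a bounded operator on $\cW$, if
\[\|\iota_nO_ng-\bar O\iota_ng\|\ll|\varepsilon|\,\|\iota_ng\|.\]
Limits are unique by \eqref{approx}, and they respect sums and products.

\begin{proposition}\label{resolvent}
Let $\mu\notin\Cp$ belong to a complete extension of $\Cp$, to which we extend scalars. There is an $L$, independent of $r$, with the following properties. Let $n$ be a large multiple of $L$ and $g\in\cS(r)$. Put $\lambda=\lambda_n/\mu$, $f=\lambda(\lambda-U)^{-1}g$ and $w=\iota_ng$.
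\begin{enumerate}
\item We have $|f_{-n-k}-w[k]|\le\poly(k)|c|^k\|w\|$ for $k\ge0$, and $|f_{-n-k}|\le\poly(k)\|w\|$ for $-n<k<0$.
\item As $n\to\nu$, the operators $\lambda(\lambda-U)^{-1}$ have a limit $\cR$. If $w$ converges, then so do $\Phi$, $\eta$ and $\psi$, and \eqref{system} holds in the limit.
\item When $\nu=0$, these limits satisfy, for $m\ge1$,
\begin{gather}
\Res_{-m}\Phi=\frac{m\,v(m)}{2\kappa_m}\Bigl((\mu+\mu^{-1})c^m\sigma v(m)\Phi(m)-w[m]-\mu^{-1}c^m\sigma w[-m]\Bigr),\label{limit}\\
(w-\cR w)[m]=\mu c^m\sigma v(m)\Phi(m),\label{output}
\end{gather}
and $\Phi\in\cL$ is tame with no other poles.
\end{enumerate}
\end{proposition}

\begin{proof}
The eigenvalues of $U$ lie in $\Cp$, so $f$ exists. Substituting $Uf=\lambda(f-g)$ in \eqref{U} gives $\kappa_ka_k=\gamma_k-\tau c^k\sigma b_k$, where
\[\tau=2\kappa_0\mu(1+p\lambda^2),\qquad\gamma_k=\tfrac pQ\bigl(w[k]+\lambda c^{n+k}\sigma g_{n+k}\bigr).\]
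Equivalently,
\begin{equation}\label{psi}
\psi_k=\frac{\tau c^k\sigma\eta_k-\gamma_k}{\kappa_k}\quad(k\ge0),\qquad
\psi_k=\frac{c^{-k}\sigma(\gamma_k-\kappa_k\eta_k)}\tau\quad(k<0).
\end{equation}
We have $|\gamma_k|\ll\rho^k\|w\|$. Since $|c|<\rho<1$, the contribution of $\gamma$ to $\psi$ decays exponentially in both directions.

Let $\mathcal H$ be the Banach space of sequences $(\eta_k)_{k\in\mathbb Z}$ in $H$ with $|\eta_k|\,|c|^{|k|_\infty/2}\to0$. Extend all the data by zero for $k\le-n$. Substitute \eqref{psi} into \eqref{system}, and move the terms not involving $\gamma$ to the left. We obtain an equation
\[\cD_n(\Phi,\eta)=\mathcal G_n\gamma,\qquad\cD_n:\cL\times\mathcal H\to(\cB\otimes H)\times\mathcal H,\]
with $\|\mathcal G_n\gamma\|\ll\|w\|$. By Lemma \ref{beta} and \eqref{Blip}, as $n\to\nu$ we have $\cD_n=\cD^\nu+O(\varepsilon)$ in operator norm, and $\mathcal G_n\gamma=\mathcal G^\nu w+O(\varepsilon\|w\|)$. Here $\cD^\nu$ and $\mathcal G^\nu$ are obtained by putting $n=\nu$ in the rational functions, using $\lim B_n$, setting $\lambda=0$ in $\tau$ and $\gamma$, and letting $k$ run over $\mathbb Z$.

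Take $\nu=0$. Then $\Psi=\Phi$, and $\eta_k=\beta_k\Phi(|k|_\infty)$ for $k\ne0$. The poles indexed by $m$ and $-m$ coincide, so
\[\Res_{-m}\Phi=m(\beta_m\psi_m-\beta_{-m}\psi_{-m}).\]
Inserting the values in Lemma \ref{beta} gives \eqref{limit}. If $w=0$, the remaining equation is $(1-\mu\sigma)\eta_0=\Phi(0)$.

We claim that $\cD^0$ is injective. Let $(\Phi,\eta)$ lie in its kernel, with $\Phi=\Phi_h$ and $h=h^0\in\cS(s)$. Enlarging the field, choose $\lambda_*$ with
\[\lambda_*^{-1}+p\lambda_*=\tfrac Q2(\mu+\mu^{-1});\]
then $\lambda_*\notin\Cp$. Leaving $F_0$ undetermined, define
\[F_m=v(m)\Phi(m),\quad F_{-m}=-\frac{c^m\sigma F_m}{p\lambda_*}\quad(m\ge1),\qquad F'_{-j}=\lambda_*c^j\sigma F_j\quad(j\in\mathbb Z).\]
As $|F_m|\le\poly(m)$, the series $F_{\rm in}=\sum F_jz^j$ converges on $|c|<|x|<1$, and $F_{\rm out}=h+\sum F'_jz^j$ converges on $|x|=R$. By \eqref{limit}, these coefficients satisfy the relations of Proposition \ref{mellin}(1) with $\Phi$. Hence Proposition \ref{mellin}(3) and the second equality in \eqref{planch} give $\oint F_{\rm out}\,dG=\oint F_{\rm in}\,dG$ for every Laurent polynomial $G$ in $x$. So the two functions have the same Laurent expansion in $x$, apart from the constant term. Since $1-\lambda_*\sigma$ is invertible, we can choose $F_0$ to match this too. We obtain a function $F$ on $|c|<|x|\le R$ with
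\[F=h+\lambda_*VF\quad\text{on }|x|=R.\]
Thus the functional $\omega\mapsto\oint F\omega$, on differentials on $X(s)$, kills the image of $1-\lambda_*\varphi_*$. The trace $\varphi_*$ is compact and defined over $\Cp$, so that image is everything. Therefore $F$ extends to $X(r)$. By \eqref{U}, $UF-\lambda_*F$ has no principal part and is locally constant. As $U-\lambda_*$ is injective and preserves the locally constant functions, $F$ is locally constant. So every $\Phi(m)$ vanishes, and then so do the residues of $\Phi$. Hence $\Phi=0$ and $\eta=0$, as claimed.

By Proposition \ref{mellin}(5) and Lemma \ref{beta}, $\cD^0$ is the inclusion plus a compact operator. It is therefore isometric on a closed subspace of finite codimension, and has closed image. Being injective, it is bounded below. For a suitable $L$, the same then holds uniformly for $\cD_n$, with $n$ a large multiple of $L$, and for the $\cD^\nu$. So $\|\Phi\|\ll\|w\|$ and $\|\eta\|\ll\|w\|$, and \eqref{system} improves this to $|\eta_k|\le\poly(k)\|w\|$.

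By \eqref{U},
\begin{align*}
f_{-n-k}&=w[k]-\tfrac{2p}Q\mu c^k\sigma\eta_k&&(k\ge0),\\
(1+p\lambda^2)f_{-n-k}&=\tfrac Qp\kappa_k\eta_k+O(|\lambda|\rho^k\|w\|)&&(-n<k<0).
\end{align*}
This proves (1), because $|\lambda|\rho^{-n}\to0$.

For any $w\in\cW$, \eqref{approx} shows that $\mathcal G^\nu w$ lies in the closed image of $\cD^\nu$. Define $\cR w$ from the unique solution, by the last two formulae with $\lambda=0$. This solution differs from the one at $n$ by $O(\varepsilon\|w\|)$. It remains to check that the terms $f_jz^j$ with $j\ge0$ are negligible. For $\rho<\rho'<1$, part (1) and \eqref{norm} bound $f$ on $|z|=\rho'$ by $O(\rho'^{-n}\|w\|)$. So these terms contribute $O((\rho/\rho')^n\|w\|)$ to $\iota_nf$. This proves (2) and (3).
\end{proof}

\section{The spectral expansion conjecture}\label{proofmain}

Apply Proposition \ref{resolvent} over the field of Laurent series in $\mu$ converging at a fixed radius outside $p^{\mathbb Q}$. Let $e^{(n)}$ be the projection $e_\alpha$ for $\alpha=\ord(\lambda_n/\mu)$. Then
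\begin{equation}\label{laurent}
\lambda(\lambda-U)^{-1}=\sum_{i\ge0}\mu^i(U/\lambda_n)^i(1-e^{(n)})-\sum_{i\ge1}\mu^{-i}(\lambda_n/U)^ie^{(n)}.
\end{equation}
Extracting a coefficient is a bounded operation. So, by \eqref{norm}, each coefficient in \eqref{laurent} is bounded uniformly in $n$, and it has a limit as $n\to\nu$.

By \eqref{Lambda}, $\ord(\Lambda_{n+L}/\Lambda_n)\ge-2$. Enlarging $L$, we may therefore assume that $\ord\lambda_n$ increases along the multiples of $L$. Let $E_n$ be the image of $P_n=e^{(n+L)}-e^{(n)}$; it is independent of $r$. For $f\in E_n$, Proposition \ref{resolvent}(1) at $n$ and at $n+L$ gives
\[|f_{-n-k}|\le\poly(k)\min(1,|c|^k)\,\|\iota_nf\|.\]
So the supremum in \eqref{norm} is attained with $m-n$ in a fixed finite set. It follows that $\dim E_n$ is bounded, and that on $E_n$ the norms $\|\iota_nf\|$ for different $r$ are uniformly equivalent.

If $r<r'<p/Q$ and $g\in\cS(r')$, the same proposition shows that $\|(1-e^{(n)})g\|_r\to0$. Such $g$ are dense in $\cS(r)$. To prove Theorem \ref{main}(1), it therefore suffices to bound the $e_\alpha$ on $E_n$, uniformly in $\alpha$ and $n$. For this we may take $r=\frac12$.

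We shall use the following remark twice.
\begin{itemize}
\item[$(*)$] If matrices $A$ of bounded size have $A$ and $A^{-1}$ bounded, then their slope projections are bounded.
\end{itemize}
Indeed, such a projection, or its complement, is the constant term of $t(t-A)^{-1}$ at a radius $|t|$ lying between the absolute values of the eigenvalues. There $|\det(t-A)|\ge|\det A|$, and Cramer's rule applies.

By \eqref{laurent}, the operators
\[A=U/\lambda_n,\qquad A'=\lambda_{n+L}/U\]
are uniformly bounded on $E_n$. Their product is a scalar, and by \eqref{Lambda}
\[|AA'|\asymp\prod_{0<t<L,\ Q\nmid2t}|n+t|^2.\]
Where this is bounded below, $(*)$ applies. Passing to a subsequence, we are left with the case
\[n\to\nu=-k_0,\qquad0<k_0<L,\qquad Q\nmid2k_0,\qquad|AA'|\asymp|\varepsilon|^2.\]

Let $\bar E$ be the image of the limit $\bar P$ of the $P_n$. The map $\bar P\iota_n:E_n\to\bar E$ differs from $\iota_n$ by $O(\varepsilon)$, and every element of $\bar E$ is a limit of elements of $\iota_nE_n$. So this map is an isomorphism once $\varepsilon$ is small. Using it, we regard $A=\bar A+O(\varepsilon)$ and $A'=\bar A'+O(\varepsilon)$ as operators on $\bar E$. Put
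\[B_*=\lim B_{n+k_0}(j)\,[j-n-k_0]\in\cB^\times,\qquad\mathcal C=z^{-k_0}H\subset\cW.\]
The next lemma is proved in the appendix.

\begin{lemma}\label{vanishing}
$\cL\cap B_*(\cB^+\otimes H)=0$.
\end{lemma}

\begin{lemma}\label{kernel}
In $\bar E$ we have $\Ker\bar A\cap\Ker\bar A'=\mathcal C$.
\end{lemma}

\begin{proof}
Let $w\in\bar E$, and choose $f_n\in E_n$ with $\iota_nf_n\to w$. Since $f_n$ is the constant term of \eqref{laurent} applied to $f_n$, its data $\Phi,\eta,\psi$ converge and satisfy \eqref{system} in the limit. By \eqref{U}, the limits of $a_k$ and $b_k$ are invertible multiples of $w[k]$ and $\sigma(\bar Aw)[k]$ respectively.

Suppose $\bar Aw=0$, so that all $b_k=0$. By \eqref{products}, at $n=-k_0$ we have $\beta_k=0$ precisely for $k>k_0$. None of the denominators $j_k+j_l$ in \eqref{system} vanishes, because $Q\nmid2k_0$. Hence $\Psi$ has at most simple poles at the $-j_k$ with $0\le k<k_0$, has no other poles, and vanishes at the $j_k$ with $0\le k\le k_0$. This says that $\Phi/B_*\in\cB^+\otimes H$. By Lemma \ref{vanishing}, $\Phi=0$. Now \eqref{system} gives $a_k=0$, and so $w[k]=0$, for $k<k_0$.

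Suppose instead that $\bar A'w=0$. Use the data of $A'f_n$ at the index $n+L$, which tends to $k_1=L-k_0$. In the limit all $a_k=0$, and $b_k$ is an invertible multiple of $\sigma w[k+L]$. Also $\beta_k=0$ precisely for $k<-k_1$. So $\Psi$ has poles only at the $-j_k$ with $-k_1<k<0$, and vanishes at the $j_k$ with $-k_1\le k<0$. Again $\Phi/B_*\in\cB^+\otimes H$, and $\Phi=0$. Thus $b_k=0$ for $k>-k_1$; that is, $w[k]=0$ for $k>k_0$.

Conversely, let $w\in\mathcal C$. It enters \eqref{system} only through a factor $n+k_0$, so $\mathcal G^\nu w=0$ and $\cR w=w$. At the index $n+L$ the limiting resolvent kills $z^Lw$, for the same reason. By \eqref{laurent}, $w\in\bar E$ and $\bar Aw=\bar A'w=0$.
\end{proof}

Next we bring in the Hecke operators prime to $p$. They have limits, because the function $(z\circ\gamma/z)^{-n}=(1+t_\gamma)^{-n}$ of Lemma \ref{coord}(2) is Lipschitz in $n$. In the limit, a branch $\gamma$ multiplies $z^{-k_0}$ by $\zeta_\gamma^{-k_0}$. So $\mathcal C$ is Hecke stable.

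Let $\mathbb D$ be the quaternion algebra over $\mathbb Q$ ramified at $p$ and $\infty$. Deuring's correspondence identifies $\mathcal C$ with the functions on $\mathbb D^\times\backslash\mathbb D^\times(\mathbb A_f)$ which have the level of $X$ away from $p$, and transform under the units at $p$ by a character $\vartheta$ of $\mathbb F_{p^2}^\times/\mathbb F_p^\times$. Here $\vartheta$ is $\gamma\mapsto\zeta_\gamma^{\pm k_0}$, so $\vartheta^2\ne1$.

The automorphic representations which occur have trivial central character, and so are self-dual. Their components at $p$ are two-dimensional and contain $\vartheta$ once. By the Jacquet--Langlands correspondence and strong multiplicity one \cite{JL}, $\mathcal C$ is a sum of pairwise non-isomorphic simple modules for the full Hecke algebra away from $p$. The nondegenerate symmetric form $\langle h,\sigma h'\rangle$ on $\mathcal C\cong H$ is the invariant pairing $\int h(g)h'(g\Pi)\,dg$, so these summands are mutually orthogonal. Choose an orthogonal basis of each. By the density theorem, there is a Hecke operator $T$ such that \emph{$\bar T$ has distinct eigenvalues on $\mathcal C$, and none of its eigenvectors there is isotropic}.

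Decompose $\bar E$ into the joint generalised eigenspaces of $\bar A$, $\bar A'$ and $\bar T$. Grouping the nearby eigenvalues of the commuting operators $A$, $A'$ and $T$ gives a decomposition of $E_n$ whose projections differ from the limiting ones by $O(\varepsilon)$. So we may work on a single summand. If $\bar A$ or $\bar A'$ is invertible on it, $(*)$ applies. Otherwise both are nilpotent, $\bar A\bar A'=0$, and by Lemma \ref{kernel} their common kernel has dimension at most $1$. There are three cases.

\emph{Case 1: $\bar A=\bar A'=0$.} Then $A/\varepsilon$ and its inverse are bounded, and $(*)$ applies.

\emph{Case 2: exactly one is nonzero}, say $\bar A$. Then $A'=O(\varepsilon)$, so $\|A^{-1}\|\ll|\varepsilon|^{-1}$. The kernel of $\bar A$ is a line, so its adjugate is nonzero. Hence $|\det A|\gg|\varepsilon|$. As $\bar A$ is nilpotent, every non-leading coefficient of the characteristic polynomial of $A$ is $O(\varepsilon)$. For small $\varepsilon$ the Newton polygon is therefore a single segment, and each $e_\alpha$ is $0$ or $1$ on this summand.

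\emph{Case 3: both are nonzero.} We show that this cannot happen. The image of each operator meets the common kernel. So there are $w,w'$ and an eigenvector $z^{-k_0}h\in\mathcal C$ of $\bar T$ with $\bar Aw=\bar A'w'=z^{-k_0}h$. On $\cS(\frac12)$ consider the form
\[(f,f')=c^n\sum_{m\ge1}mc^{-m}\langle f_{-m},\sigma f'_{-m}\rangle=\sum_{k>-n}(n+k)c^{-k}\bigl\langle(\iota_nf)[k],\sigma(\iota_nf')[k]\bigr\rangle,\]
where in this paragraph $f'$ is simply a second function. The form is bounded by $\|\iota_nf\|\,\|\iota_nf'\|$. By \eqref{U} and the identity $\oint f\,df'=0$, the operator $U$ is self-adjoint for it. Let $f,f'\in E_n$ correspond to $w,w'$. Then
\[(Af,A'f')=(f,AA'f')=O(\varepsilon^2).\]
But $\iota_nAf$ and $\iota_nA'f'$ both equal $z^{-k_0}h+O(\varepsilon)$, so
\[(Af,A'f')=\varepsilon c^{-k_0}\langle h,\sigma h\rangle+O(\varepsilon^2).\]
Thus $h$ is isotropic, contrary to the choice of $T$.

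The $e_\alpha$ are therefore uniformly bounded on $\cS(r)$. Taking $\Gamma$-invariants proves Theorem \ref{main}(1).\qed

\section{Divergent expansions}

As $n\to0$, the limit of the action of $\Gamma$ is its natural action on $\cW$. Averaging \eqref{approx}, we see that each $w\in\cW^\Gamma$ is a limit of $\iota_ng_n$ with $g_n\in\cS_0(N,r)$. For a dense set of $w$ we can also arrange that $\|g_n\|_{1/Q}\ll1$.

\begin{proof}[Proof of Theorem \ref{main}(2)]
Keep $1/Q<r<p/Q$ and the $\mu$ of \S\ref{proofmain}, and let $n\to0$. Let $\bar e$ be the limit of $e^{(n)}$. For $w=\lim\iota_ng_n$ put
\[\Theta(w)=\lim\Lambda_n^{-1}\Phi_{(1-e^{(n)})g_n}.\]
This is the constant term in $\mu$ of the function $\Phi$ of Proposition \ref{resolvent}(3), and it is continuous and linear in $w$.

Suppose that $\Theta$ vanishes on $\cW^\Gamma$, and let $w\in(1-\bar e)\cW^\Gamma$. By \eqref{laurent}, every $\mu$-coefficient of the corresponding $\Phi$ is a value of $\Theta$, so $\Phi=0$. Then \eqref{limit} gives $w[k]=0$ for all $k\ne0$. Now take $w=(1-\bar e)w_0$, where $w_0$ is a high power of $\prod_{\gamma\in\Gamma}z^{-1}\circ\gamma$, with dominant term of degree $-k$. Then $|w_0[k]|=1$, while Proposition \ref{resolvent}(1) gives $|w[k]-w_0[k]|\le\poly(k)(|c|/\rho)^k$. This is a contradiction.

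So there are $g_n\in\cS_0(N,r)$, bounded on $X(1/Q)$, for which $\Lambda_n^{-1}((1-e^{(n)})g_n)^0$ converges to a nonzero element of $\cS(s)$. This limit is nonzero on the ordinary locus, where $1-VU$ is bounded. Hence $\|(1-e^{(n)})g_n\|_0\gg|\Lambda_n|$.

Choose $n/Q$ to have more and more base $p$ digits equal to $\lfloor Q/2\rfloor$, widely separated and in higher and higher positions, with all other digits zero. Each such digit contributes at least $1$ to $s_p(n)-s_p(2n/Q)$. So $n\to0$, and $|\Lambda_n|\to\infty$ by \eqref{Lambda}. The Banach--Steinhaus theorem gives an $h\in\cS_0(N,1/Q)$ with $\|e_\alpha h\|_0$ unbounded. It serves for every smaller radius too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(1)]
Suppose there is a Schauder basis of eigenfunctions. Work over the field of Laurent series in $\mu-1$ converging at a radius $|\mu-1|<1$ outside $p^{\mathbb Q}$. Then $\lambda=\lambda_n/\mu$ has distance at least $|\lambda|\,|\mu-1|$ from $\Cp$. The coordinate projections of a Schauder basis are uniformly bounded. Letting $n\to0$, we obtain
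\begin{equation}\label{simple}
\|\cR w\|\le C_0\,|\mu-1|^{-1}\|w\|\qquad(w\in\cW^\Gamma),
\end{equation}
with $C_0$ independent of the radius. We shall show that an Eisenstein series forces a double pole at $\mu=1$.

Let $\omega=d\log(\Delta(q^N)/\Delta(q))$. It is a nonzero differential on $X_0(N)$, with at most simple poles at the cusps and no other poles, and $T_p\omega=Q\omega$. Let $G$ be a primitive of $\omega$ on the supersingular discs. The equation for $T_p$ says that, on $|x|=R$,
\[p\sum_jG_j'z^j+\sum_{j\ge0}G_jz^j=Q\sum_{j\ge0}c^j\sigma G_jz^{-j}+\text{constant}.\]
The terms on the left come from the non-canonical subgroups and the canonical subgroup respectively. Hence $G^\flat_{-m}=-c^m\sigma G_m$ for $m\ge1$.

For $f\in\cS(s)$ the differential $f^0\omega$ is holomorphic on $X(s)$, so $\oint f^0dG=0$. By Proposition \ref{mellin}(3), the limit $\Phi\in\cL$ attached to $w$ satisfies
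\[\sum_{m\ge1}\kappa_m\bigl(\langle\Res_{-m}\Phi,\Phi_G(m)\rangle-\langle\Phi(m),\Res_{-m}\Phi_G\rangle\bigr)=0.\]
Using \eqref{limit} and \eqref{output}, this becomes
\[(1-\mu^{-1})^2\sum_{m\ge1}m\bigl\langle(w-\cR w)[m],G_m\bigr\rangle=\sum_{m\ge1}m\bigl\langle w[m]+\mu^{-1}c^m\sigma w[-m],G_m\bigr\rangle.\]
By \eqref{simple}, the left side is $O(|\mu-1|)$. The right side is $\oint w(\omega-\varphi^*\omega)+O(|\mu-1|)$. Both constants are independent of the radius. Hence $\oint w(\omega-\varphi^*\omega)=0$ for all $w\in\cW^\Gamma$.

As $\omega-\varphi^*\omega$ is $\Gamma$-invariant, it must vanish on $|z|=\rho$. But relative to $dz/z$, the expansion of $\omega$ has only positive powers of $z$, and that of $\varphi^*\omega$ only negative powers. So $\omega=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}(2)]
Let $\chi$ be the quadratic character modulo $M$, so that $\chi(p)=-1$ and $p$ is inert in $\mathbb Q(\sqrt{-M})$. Twisting $q$-expansions by $\chi$ defines an operator $T_\chi$ in level $N=M^2$. It is a linear combination of correspondences prime to $p$, and $T_\chi U=-UT_\chi$.

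Use the notation of \S\ref{proofmain} with $k_0=L/Q$, so that $\vartheta$ has order $Q$. The field $\mathbb Q(\sqrt{-M})$ has a Hecke character of type $(1,0)$ and conductor $(\sqrt{-M})$ whose theta series has trivial character. Twist it by a ring class character of conductor $p$ inducing $\vartheta$ on the units at $p$. This gives a newform of weight $2$ and level $\Gamma_0(M^2p^2)$, equal to its own twist by $\chi$.

Its transfer to $\mathbb D$ gives a vector $w\in\mathcal C^\Gamma$. This vector spans the common kernel, in $\mathcal C^\Gamma$, of finitely many operators $\bar T_l-t_l$, with $l\nmid Np\ell$ prime. Twisting takes the new vector of this representation to a nonzero new vector of its twist. So $\bar T_\chi w=tw$ with $t\ne0$.

Suppose that $\sum\pi_\lambda h$ always converges. Then the $\pi_\lambda$ are uniformly bounded on $\cS_0(N,r)$. Choose signs with $\operatorname{sgn}(-\lambda)=-\operatorname{sgn}(\lambda)$, and put $J=\sum\operatorname{sgn}(\lambda)\pi_\lambda$ on $E_n^\Gamma\cong\bar E^\Gamma$. These involutions are uniformly bounded. They commute with $A$, $A'$ and the $T_l$, and they anticommute with $T_\chi$.

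By Lemma \ref{kernel}, $w$ spans the common kernel of $\bar A$, $\bar A'$ and the $\bar T_l-t_l$ in $\bar E^\Gamma$. Hence $Jw=t'_nw+o(1)$, and $J^2=1$ forces $|t'_n|=1$ for large $n$. Therefore
\[0=(JT_\chi+T_\chi J)w=2tt_n'w+o(1),\]
which is impossible.
\end{proof}

\section{Appendix: Cuspidal types at $p$}

We prove Lemma \ref{vanishing} by showing that an element of $\cL\cap B_*(\cB^+\otimes H)$ comes from a holomorphic function on a complete modular curve of level $p$.

Since $Q\nmid2k_0$, the group $\PGL_2(\mathbb F_p)$ has a cuspidal representation $\mathsf V$ whose restriction to the non-split torus, cyclic of order $Q$, is the sum of the characters with exponents other than $\pm k_0$. It has dimension $p-1$, is self-dual, and has no vectors fixed by $\mathrm{SL}_2(\mathbb F_p)$. Its restriction to the Borel subgroup is the irreducible representation on the functions on $\mathbb F_p$ with sum zero. (For $p=2$ it is the sign character of $S_3$.)

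Let $\mathcal F$ be the vector bundle on $X$ associated with $\mathsf V$ and the cover classifying bases of $E[p]$ up to scalars. Holomorphic functions on that cover are locally constant, so $H^0(X,\mathcal F)=0$. Over $X(ps)$ the canonical subgroup reduces the structure group to the Borel subgroup, and $\varphi:X(s)\to X(ps)$ classifies the other subgroups. So sections of $\mathcal F$ over $X(ps)$ are functions on $X(s)$ with trace zero.

Let $\cE$ be the space of sections of $\mathcal F$ over one of the complementary closed discs. Restricting to the boundary, we regard $\cE$ as a closed space of functions $F=F^0$ on a circle $|x|=R$; a coordinate on the disc becomes $y$. By Proposition \ref{mellin}(4), $\cE$ is isomorphic to a closed subspace $\cM=\{\Phi_F:F\in\cE\}$ of $\cB$. It suffices to prove that
\[\cM=B_*\cB^+.\]
For then, if $\Phi_f\in B_*(\cB^+\otimes H)$, the function $f^0$ extends to a global section of $\mathcal F$, and is zero.

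The cover is \'etale over the disc, so $\cE$ is stable under $\partial=-y\,d/dy$. The Teichm\"uller automorphisms of the formal group act on the cover. They induce the substitutions $x\mapsto\zeta x$ with $\zeta^Q=1$, and they act on the fibre at $y=0$ through the non-split torus. Thus $\cM$ is stable under multiplication by $j$ and under projection to each class. These generate a dense subring of $\cB^+$, so $\cM$ is a $\cB^+$-module.

By Schur's lemma, the trace form on the boundary is a multiple of the invariant form on $\mathsf V$. Hence $\oint F\,dG=0$ for $F,G\in\cE$. By Proposition \ref{mellin}(3), $\Phi_F(j)\Phi_G(-j)$ is orthogonal to $\cB^+$, and so belongs to $\cB^+$. Multiplication by $y$ permutes the components of $Z$ cyclically, so $\cM$ is nonzero on each of them. Since $\cB^+$ is a product of principal ideal domains, it follows that $\cM=g\cB^+$ for some $g\in\cB$ which is nonzero on every component.

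The quotient $\cE/y\cE$ is killed by $\partial$. It has dimension $1$ in each class other than $\pm k_0$, and dimension $0$ in those two. By Proposition \ref{mellin}(2), this means that
\[\frac{v(j+1)}{v(j)}\,\frac{g(j+1)}{g(j)}\]
is a unit of $\cB^+$ times the function equal to $1$ on the classes $\pm k_0$ and to $j$ on the others. The same is true with $B_*$ in place of $g$. Indeed, for $B_m(j)[j-m]$ the ratio is $u(j)j/([j-m][j+m])$ by \eqref{shift}, and $m=n+k_0$ tends to $0$ in the class $k_0$.

Put $t=g/B_*$. Then $t(j+1)/t(j)$ is a unit of $\cB^+$, and so is $t(j+QD)/t(j)$. Fix a component of $Z$. The zeros of $t$ on it form a finite set stable under translation by $QD$, so there are none. By Motzkin's factorisation of units on a disc with holes (see \cite[Chapter 2]{FvdP}), we can write $t=t^+t^-$ uniquely, where $t^+$ is a unit on the disc, and $t^-$ is invertible on the affine line minus the holes and is asymptotic to a power of $j$ at infinity. Uniqueness gives $t^-(j+QD)=t^-(j)$. So $t^-$ takes some value infinitely often on an affinoid, and is constant. Hence $t$ is a unit of $\cB^+$, and $\cM=B_*\cB^+$.\qed

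\end{document}
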